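\documentclass{amsart}
\usepackage{amssymb,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainlemma}[thm]{Main Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}{Claim}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\newcommand{\NTP}{\mathrm{NTP}_2}
\newcommand{\TP}{\mathrm{TP}_2}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cov}{\sqsubseteq}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}
\title{On $\omega$-categorical groups of finite op-dimension}
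\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that an $\omega$-categorical group of finite op-dimension is
abelian-by-finite. More generally, an $\omega$-categorical $\NTP$ group with
boundedly many independent definable chains of subgroups is
finite-by-abelian-by-finite. No bound on the dp-rank or the burden is assumed.
\end{abstract}
\maketitle

\section{Introduction}

One expects a model theoretically tame $\omega$-categorical group to be close to
abelian. Kaplan, Levi and Simon \cite{KLS} proved that it is nilpotent-by-finite
when it is dp-minimal. We replace dp-minimality by a bound on the number of
independent orders, in the following sense.

A structure has \emph{op-dimension} at least $n$ if there are formulas
$\varphi_i(x,y_i)$, with $x$ a single variable, and parameters $a_{i,j}$ in the
monster model ($i<n$, $j<\omega$), such that for every $\eta:n\to\omega$ some
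element $c$ satisfies $\varphi_i(c,a_{i,j})$ exactly when $j<\eta(i)$. This
notion is due to Guingona and Hill \cite{GH}. The op-dimension is at most the
dp-rank, and its finiteness implies NIP. It is zero precisely for stable
structures, whatever their dp-rank.

\begin{thm}\label{thm:op}
Every $\omega$-categorical group of finite op-dimension is abelian-by-finite.
\end{thm}

The only orders that matter in the proof are chains of subgroups. Write
$H\lesssim K$ if $H\cap K$ has finite index in $H$, and $H\sim K$ if
$H\lesssim K\lesssim H$. Throughout, ``definable'' allows parameters and
imaginaries, and a \emph{space} is a definable vector space over a finite prime
field.

\begin{defn}
A space is \emph{long} if it has uniformly definable subgroups $H_i$,
$i<\omega$, with $H_{i+1}\lesssim H_i$ and $H_{i+1}\not\sim H_i$ for all $i$.
Otherwise it is \emph{short}. The \emph{chain rank} $\rk(G)$ of a definable group
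$G$ is the supremum of the $n$ such that some definable section of $G$ is a space
which is a direct sum of $n$ long subspaces.
\end{defn}

Recall that a theory is $\NTP$ if no formula has an infinite array of instances
in which each row is pairwise inconsistent and each choice of one instance from
every row is consistent.

\begin{thm}\label{thm:main}
Let $G$ be a group definable in an $\omega$-categorical $\NTP$ theory. If
$\rk(G)$ is finite, then $G$ is finite-by-abelian-by-finite.
\end{thm}

The closest earlier result is that of Dobrowolski and Wagner \cite{DW}, who
strengthened \cite{KLS} by reaching this conclusion for groups of finite burden.
The chain rank is at most the burden, so Theorem \ref{thm:main} contains their
theorem on groups. The conclusion was also obtained for superstable groups by
Baur, Cherlin and Macintyre \cite{BCM} and for supersimple groups by Evans and
Wagner \cite{EW}. A long space gives the strict order property, so these results,
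and the stable case conjectured in \cite{BCM}, belong to chain rank zero. Theorem
\ref{thm:main} allows the two kinds of behaviour together: the group may have
chains of subgroups, and its short sections may have any burden. In other
directions, Krupi\'nski \cite{Kru} showed that $\omega$-categorical NIP groups
with fsg are nilpotent-by-finite, and Wagner \cite{Wag} showed that every
dp-minimal group is nilpotent-by-finite.

As in \cite{BCM,EW,DW}, most of the work concerns bilinear maps. In Section
\ref{sec:finite} we exclude maps with finite annihilators, using only
$\omega$-categoricity. In Section \ref{sec:chains} we deduce that under $\NTP$
nontrivial bilinear maps live on long spaces, and then argue modulo the short
spaces. Section \ref{sec:groups} treats groups. We do not settle whether NIP or
$\NTP$ alone suffices; see Problem \ref{prob}.

\section{Bilinear maps with finite annihilators}\label{sec:finite}

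\subsection{Introduction}

We work in a monster model of an $\omega$-categorical theory. In this section and
the next, all spaces are over a fixed field $\Fp$, and $V\times W\to U$,
$(c,w)\mapsto cw$, is a definable bilinear map of spaces. We name the parameters
defining it. It \emph{has finite annihilators} if $\ann(c)\le W$ and
$\ann(w)\le V$ are finite for all $c\ne0$ and $w\ne0$.

\begin{prop}\label{prop:finite}
If the map has finite annihilators, then $V$ or $W$ is finite.
\end{prop}

From a counterexample we will build a tuple of bounded length that codes
arbitrarily many elements. The coding adapts the idea of universal hashing
\cite{CW}, with a dimension in place of cardinality. The fields of germs used
below are a variant of the quasi-endomorphism rings of \cite{BCM,EW,DW}.

\subsection{What we get from $\omega$-categoricity}

We use the following consequences of the Ryll-Nardzewski theorem freely. Here $A$
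is a finite set.
\begin{enumerate}
\item Each sort has finitely many $A$-invariant subsets, and they are
$A$-definable. So an integer which depends only on the type over $A$ of a tuple
from a fixed sort is bounded. This applies to the size of $\acl(Aa)$ in a given
sort, and to finite sizes and indices in a definable family.
\item The subgroup generated by a definable subset of a definable group is
definable, and is generated in boundedly many steps. Definable groups are locally
finite and have finite exponent.
\end{enumerate}

For nonempty definable sets write $X\cov Y$ if there is a finite $A$ such that
every $x\in X$ lies in $\acl(Ay)$ for some $y\in Y$. For an infinite definable
set $P$ let
\[
\delta_P(X)=\inf\{n/m : m\ge1,\ n\ge0,\ X^m\cov P^n\}.
\]
This is monotone under $\cov$ and subadditive on products, it vanishes on finite
sets, and $\delta_P(X^k)=k\delta_P(X)$. Moreover $\delta_P(P)=1$. Indeed,
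otherwise $P^{n+1}\cov P^n$ for some $n$, over some $A$. By iteration every
finite subset of $P$ then lies in $\acl(Aa)$ for some $a\in P^n$, contrary to
(1).

Let $\cA_A$ be the abelian category of $A$-definable spaces and $A$-definable
linear maps. A \emph{Serre class} is a class of objects closed under
isomorphisms, subobjects, quotients and extensions. The quotient by a Serre class
is an abelian category, and the quotient functor is exact and kills exactly that
class \cite{Gab}. Subobjects in the quotient are represented by subspaces.
Morphisms $X\to Y$ are represented by maps $X'\to Y/Y'$, with $X/X'$ and $Y'$ in
the class. By (1), any quotient of $\cA_A$ has finite $\Hom$-sets, and each
object has finitely many subobjects. Subobjects are \emph{independent} if their
sum is direct.

The next lemma is a form of the shrunk subspace criterion from the theory of
noncommutative rank. Here $V_0Y$ denotes the span of the products.

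\begin{lem}\label{lem:slow}
Let $\cQ$ be a quotient of $\cA_A$, let $V_0\le V$ be a finite subspace contained
in $\dcl(A)$, and let $C$ be a positive integer. Suppose that for all $k\ge1$,
every morphism $W^{Ck}\to U^k$ given by a matrix over $V_0$ has nonzero kernel in
$\cQ$. Then there are a simple subobject $S$ of $W$ and a nonzero $\Fp$-subspace
$Y\le\Hom_\cQ(S,W)$ with $\dim V_0Y\le C\dim Y$.
\end{lem}
\begin{proof}
Choose the matrix uniformly at random. At most $p^{Ck\dim Y}$ tuples in
$\Hom_\cQ(S,W)^{Ck}$ span a given $Y$, and each is killed with probability
$p^{-k\dim V_0Y}$. There are finitely many pairs $(S,Y)$. So if the conclusion
fails, the expected number of nonzero tuples killed is $O(p^{-k})$. For large
$k$, the kernel of some matrix therefore has no simple subobject, and is zero.
\end{proof}

\subsection{Germs along an indiscernible array}\label{sub:germs}

Let $W$ be any space definable over a finite set $E$. Let
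$(c_{i,t})_{t\in\mathbb Q}$, $i\in J$, be finitely many rows, mutually
indiscernible over $E$. A \emph{box} is a finite set of entries, and a
\emph{path} has one entry in each row. We name entries by their indices, and we
allow a fixed bound on the number of entries a box has in each row. Suppose that
each box $B$ is given a Serre class $\cS_B$ in $\cA_{EB}$, containing the finite
spaces, such that:
\begin{enumerate}
\item[(a)] An automorphism over $E$ taking $B$ to $B'$ takes $\cS_B$ to
$\cS_{B'}$.
\item[(b)] If $B\subseteq B'$ then $\cS_B\subseteq\cS_{B'}$, and the two classes
contain the same $EB$-definable subspaces of powers of $W$.
\end{enumerate}
``Over $B$'' will mean ``in $\cA_{EB}/\cS_B$''. Enlarging the box gives an exact
functor which keeps nonzero subobjects of $W$ nonzero. We may add entries to $E$
and shrink the rows to intervals avoiding them.

An $E$-definable $Z\le W$ is \emph{uniform} over $B$ if it has exactly one simple
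subobject $\Sigma_B$ over $B$. Equivalently, it is nonzero and any two nonzero
subobjects meet. In this case a \emph{germ} $Z\to X$ over $B$ is a morphism
$\Sigma_B\to X$. Nonzero germs are monic. The germs $Z\to Z$ are the
endomorphisms of $\Sigma_B$, so they form a finite field, by the theorems of
Schur and Wedderburn.

If $B'\subseteq B$, then $Z$ is uniform over $B'$ as well, and restriction to
$\Sigma_B$ embeds the germs over $B'$ in the germs over $B$. So an identity
between germs can be checked over any box that defines them and over which $Z$ is
uniform. By (a), it is preserved when entries are moved without changing their
order.

Let $X$ be $E$-definable and let $\phi:Z\to X$ be a germ over the path $0$. Write
$\phi_\pi$ for its conjugate over the path $\pi$. For $I\subseteq J$ let $1_I$ be
the characteristic function of $I$, and put
\[
\Delta_I\phi=\sum_{I'\subseteq I}(-1)^{|I\setminus I'|}\phi_{1_{I'}} .
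\]

\begin{lem}\label{lem:diff}
Let $L\ge2$, and suppose that $Z$ is uniform over all boxes with at most $L+2$
entries in each row. If $\Delta_I\phi\ne0$, then $X$ has $L^{|I|}$ independent
nonzero subobjects over a box with at most $L$ entries in each row.
\end{lem}
\begin{proof}
Adding the other entries of the path to $E$, we may assume $I=J$. Let $B$ have
the entries $1,\dots,L$ in each row. It is enough to show that the sum map
$\bigoplus_\pi\Sigma_B\to X$ of the $\phi_\pi$, $\pi\subseteq B$, is monic. If
not, take a minimal set of summands on which it has a nonzero kernel. This kernel
projects isomorphically onto each of these summands. So we get a relation
\[
\sum_\pi\phi_\pi\lambda_\pi=0,
\]
where the $\lambda_\pi$ are germs $Z\to Z$ over $B$ and $\lambda_\rho=1$ for some
path $\rho$.

Add the entries $\rho(i)+\frac13$ and $\rho(i)+\frac23$ to row $i$, for each $i$.
Consider a germ $\lambda:Z\to Z$ whose parameters omit the two new entries of row
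$i$. Let $\lambda'$ and $\lambda''$ be obtained by moving $\rho(i)$ to these two
entries. The pairs $(\lambda,\lambda')$, $(\lambda,\lambda'')$ and
$(\lambda',\lambda'')$ are conjugate. If $\lambda\neq0$, then $\lambda$ and
$\lambda'$ have the same order in a finite field, so $\lambda'=\lambda^k$ for
some $k$. Then $\lambda''=\lambda^k=\lambda'$, and hence $\lambda'=\lambda$.

Therefore we may move $\rho(i)$ to $\rho(i)+\frac13$ in any set of rows, and the
relation holds with the same coefficients. Take the alternating sum over all sets
of rows. The terms with $\pi\ne\rho$ cancel, and what remains says that a
conjugate of $\Delta_J\phi$ is zero, a contradiction.
\end{proof}

\subsection{What we get from finite annihilators}

For the rest of this section, assume that $V$ and $W$ are infinite and the map
has finite annihilators. Thus if $\sum_i c_iw_i=u$ and $w_j\ne0$, then $c_j$ is
algebraic over $u$, the $w_i$ and the other $c_i$. We call this \emph{solving
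for} $c_j$. It works equally well with the sides exchanged.

Suppose that $G_0,G_1,\dots$ are infinite subspaces, alternately of $V$ and of
$W$, starting with either. Suppose that $a_j\in G_j^{N_j}$, where
$1\le N_j\le N_{j+1}\le2N_j$, and that $G_j$ is definable over $a_{<j}$. For
$j<k$ let $T_{j,k}$ be the set of \emph{tails} $(a'_i,c_i)_{j<i\le k}$ such that
\[
a'_{j+1}\dots a'_k\equiv_{a_{\le j}}a_{j+1}\dots a_k
\quad\text{and}\quad c_i\in(G'_i)^{N_i},
\]
where $G'_i$ is the corresponding conjugate of $G_i$. This set is definable over
$a_{\le j}$.

\begin{lem}\label{lem:code}
Suppose that $G_j^{N_j}\not\cov G_j^{N_j-1}\times T_{j,k}^2$ for all $j<k$. Then
only finitely many elements occur as entries of the tuples $a_j$.
\end{lem}
\begin{proof}
Fix $k$. Pad $(a'_{i+1},c_{i+1})$ with zeros to form an $N_i\times4$ matrix
$z_{i+1}$, and define elements of $U^4$ by
\[
h_k=0,\qquad h_i=h_{i+1}+c_iz_{i+1}.
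\]
Both $z_{j+1}$ and $h_{j+1}$ are functions of a tail in $T_{j,k}$. Call
$c\in G_j^{N_j}$ \emph{good} if, as the tail varies, $h_{j+1}+cz_{j+1}$
determines $z_{j+1}$. If $c$ is not good, two tails witnessing this let us solve
for an entry of $c$. So by the hypothesis there is a good $c_j$ for each $j<k$.

Use these $c_j$, any $c_k$, and the actual tuples $a_j$. Then
$z_{j+1},h_{j+1}\in\dcl(a_{\le j},c_j,h_j)$ for $j<k$. By induction
$a_{\le k}\subseteq\dcl(a_0,c_0,h_0)$. So the number of elements occurring in
$a_{\le k}$ is bounded independently of $k$.
\end{proof}

Call the map \emph{balanced} if $\delta_{V\times W}(V)$ and
$\delta_{V\times W}(W)$ are both positive. At least one of them always is, since
their sum is at least $1$.

\begin{lem}\label{lem:balanced}
The restriction of the map to some pair of infinite definable subspaces is
balanced.
\end{lem}
\begin{proof}
We first show that if $\delta_{V\times W}(W)>0$, then $W\cap\acl(V\cup\{a\})$ is
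infinite for some $a\in W$. We may assume that the products generate $U$, so that
$\delta_{V\times W}(U)<\infty$. Then for some integer $C$, no definable linear
map $W^{Ck}\to U^k$ has finite kernel. Apply Lemma \ref{lem:slow} to any finite
$V_0\le V$, with $A=V_0$, modulo the finite spaces. Nonzero elements of $V_0$ act
as monomorphisms, so $\dim V_0\le\dim V_0Y\le C\dim Y$.

Represent $Y$ by a vector space of $V_0$-definable maps from an infinite space to
a quotient of $W$ by a finite subspace. Each nonzero one has finite kernel.
Choose a point $s$ outside all these kernels, and let $a\in W$ lift $y(s)$ for
some $y\ne0$. Then $s\in\acl(V_0a)$, so $\acl(V_0a)$ contains at least $|Y|$
elements of $W$. As $V_0$ is arbitrarily large and $a$ has only finitely many
possible types, the assertion follows. The subspace $W\cap\acl(V\cup\{a\})$ is a
finite union of types over $a$. So it is $a$-definable, and it is $\cov V^r$ for
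some $r$.

Now suppose that no restriction is balanced. Write $\delta_j$ for
$\delta_{G_j\times G_{j+1}}$. Start with $\{G_0,G_1\}=\{V,W\}$, ordered so that
$\delta_0(G_0)>0$. Given $\delta_j(G_j)>0$, apply the assertion over $a_{<j}$ to
get $a_j\in G_j$ for which
\[
G_{j+2}=G_j\cap\acl(G_{j+1}\cup a_{\le j})
\]
is infinite. Since $G_{j+2}\cov G_{j+1}^r$ for some $r$, we have
$\delta_{j+1}(G_{j+1})>0$, and we can continue.

Take all $N_j=1$. The entries of a tail in $T_{j,k}$ lie in $G_{j+1}$ or
$G_{j+2}$, as these spaces are definable over $a_{\le j}$. By assumption
$\delta_j(G_{j+1})=0$, so $\delta_j(G_{j+2})=\delta_j(T_{j,k})=0<\delta_j(G_j)$.
By Lemma \ref{lem:code}, all the $G_j$ are definable over one finite set. This is
impossible, since $G_0>G_2>G_4>\cdots$ is strictly decreasing.
\end{proof}

So we may assume that the map is balanced and that the products generate $U$. We
also pass to the reduct with sorts $V,W,U$, their additions and the bilinear map.
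This can only increase $\delta=\delta_{V\times W}$, so the map stays balanced.
Every definable set now has finite $\delta$, by (2). Fix an integer $C\ge2$ with
\[
C\ge2\delta(U)/\min(\delta(V),\delta(W)).
\]
Everything below holds with $V$ and $W$ exchanged.

\begin{lem}\label{lem:dim}
\begin{enumerate}
\item[(i)] Let $S\subseteq T\times W^k$ be definable, with
$\delta(S_t)\le\varepsilon$ for all nonempty fibres. Then
$\delta(S)\le\delta(T)+C\varepsilon$. In particular
$\delta(H')\le\delta(H'/H)+C\delta(H)$ for definable $H\le H'\le W^k$.
\item[(ii)] For definable $X_1,\dots,X_n\le W$, we have
$\sum_i\delta(X_i)\le\frac C2\,\delta(\prod_iX_i)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) We may assume that all fibres are nonempty. Fix $m$, and let $n$ be least
with $n\delta(V)>2m\varepsilon$. For $t\in T^m$ let
$S_t=\prod_iS_{t_i}\subseteq W^{km}$. As $t$ has finitely many possible types,
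there are $a,b,\ell$ with $b/a<n\delta(V)$ such that, for every $t$, the relation
$S_t^{2a}\cov(V\times W)^b$ holds over some tuple from $(V\times W\times U)^\ell$.

We claim that some finite list of $n\times km$ matrices over $V$ contains, for
each $t$, a matrix which is injective on $S_t$. Otherwise, for any list of $La$
matrices there is a $t$ such that each of them identifies two points of $S_t$.
Solving for one column of each matrix gives
\[
V^{Lankm}\cov V^{Lan(km-1)}\times(V\times W)^{Lb}\times(V\times W\times U)^\ell .
\]
So $Lan\,\delta(V)\le Lb+O(1)$, which fails for large $L$.

By the claim, $S^m\cov T^m\times U^n$. Hence
$\delta(S)\le\delta(T)+\frac nm\delta(U)$, and we let $m\to\infty$.

(ii) We may assume that all $\delta(X_i)>0$. Fix $m$, and let $n_i$ be greatest
with $n_i\delta(U)<m\delta(X_i)$. No $n_i\times m$ matrix over $V$ is injective
on $X_i^m$. Solving for a column gives $V^{n_im}\cov V^{n_i(m-1)}\times X_i^m$.
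Taking the product over $i$, we get $\sum_in_i\delta(V)\le m\delta(\prod_iX_i)$.
Again let $m\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:finite}}

To apply Lemma \ref{lem:code} once more, we need subspaces of prescribed small
dimension which are defined from few parameters.

\begin{mainlemma}\label{lem:scales}
Let $K=2C^2$. There is $\eta>0$ such that the following holds for all large $N$.
If $X\subseteq V$ is infinite and definable, and
$2^{-\eta\sqrt N}\le\kappa\le\delta(W)$, then there are $a\in X^N$ with distinct
entries and an $a$-definable subspace $G\le W$ with $\kappa/K<\delta(G)\le\kappa$.
\end{mainlemma}
\begin{proof}
Suppose there are no such $a$ and $G$. Put $\varepsilon=\kappa/K$ and
$\gamma=\lfloor\sqrt{N/11}\rfloor$. Take $\gamma$ mutually indiscernible rows
$(c_{i,t})_{t\in\mathbb Q}$ of distinct elements of $X$. We allow boxes with at
most $10\gamma+1$ entries in each row, hence at most $N$ in all. So no subspace
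of $W$ defined over a box has dimension in $(\varepsilon,\kappa]$.

Let $\cS_B$ consist of the spaces with a finite $B$-definable filtration whose
factors have dimension at most $\varepsilon$. This is a Serre class. For a
subspace of $W$ in $\cS_B$, induction along the filtration shows that it has
dimension at most $\varepsilon$. Indeed, Lemma \ref{lem:dim}(i) bounds each new
term by $(C+1)\varepsilon\le\kappa$, and hence by $\varepsilon$. So a
$B$-definable subspace of $W^n$ is in $\cS_B$ if and only if its projections to
$W$ have dimension at most $\varepsilon$. In that case its dimension is at most
$n\varepsilon$. In particular, conditions (a) and (b) of Subsection
\ref{sub:germs} hold.

If $X_1,\dots,X_n\le W$ are nonzero and independent over a box, then each
$\delta(X_i)>\kappa$, and the kernel of the sum map has dimension at most
$n\varepsilon$. By Lemma \ref{lem:dim},
\[
n\kappa\le\tfrac C2(1+Cn\varepsilon)=\tfrac C2+\tfrac14n\kappa,
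\]
so $n\le C/\kappa$. We will find such a family with
\begin{equation}\label{eq:many}
n\ge2^{\gamma/(4C+8)-1}.
\end{equation}
This is a contradiction when $\eta$ is small and $N$ is large in terms of $C$.

\emph{Step 1: slow growth.} If a matrix $W^m\to U^k$ defined over a box $B$ has
its kernel in $\cS_B$, then $m\delta(W)\le k\delta(U)+Cm\varepsilon$. As
$C\varepsilon\le\delta(W)/2$, this forces $m\le Ck$. Let $V_0$ be spanned by the
path $0$. By Lemma \ref{lem:slow}, over this path there are a simple $S\le W$ and
$0\ne Y\le\Hom(S,W)$ with $\dim V_0Y\le(C+1)\dim Y$.

\emph{Step 2: a uniform subspace.} Let $B_0$ be the path $0$. Obtain $B_{k+1}$
from $B_k$ by adding, in each row, five entries on each side of $0$, closer to
$0$ than all earlier ones. Suppose that for all $k<\gamma$, no nonzero subobject
of $S$ over $B_k$ is uniform over $B_{k+1}$. Then repeated splitting gives
$2^\gamma$ independent nonzero subobjects, and \eqref{eq:many} holds.

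So assume that some $B_k$-definable $S'\le S$ is uniform over $B_{k+1}$, where
$k<\gamma$. Add $B_k\setminus B_0$ to the base, and shrink each row to the gap
around $0$, reindexed by $\mathbb Q$. Now each conjugate $S'_\pi$ is uniform over
every box which contains $\pi$ and has at most five entries in each row.

\emph{Step 3: a common domain.} Over the box with entries $0,1$ in each row,
consider the simple subobjects of the $S'_\pi$, $\pi\in\{0,1\}^\gamma$. Pairwise
nonisomorphic simple subobjects are independent. So either \eqref{eq:many} holds,
or more than $2^{7\gamma/8}$ of the paths give isomorphic subobjects. A Hamming
ball of radius $\gamma/4$ has at most $2^{0.82\gamma}$ points. So two such paths
$\pi,\pi'$ differ on a set $J$ of more than $\gamma/4$ rows.

Add to the base all entries of this box except the $\pi(i)$, $i\in J$. Keep only
the rows in $J$, shrink them around $\pi$, and reindex so that $\pi$ becomes the
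path $0$. Then $Z=S'_{\pi'}$ is defined over the base, and is uniform over boxes
with at most four entries in each row. The isomorphism is a nonzero germ
$Z\to S'_\pi$ over the path $0$. Composing it with the conjugate $Y_\pi$ of $Y$,
we get a nonzero $\Fp$-space $\Phi$ of germs $Z\to W$ over the path $0$ with
\[
\dim\Psi\le(C+1)\dim\Phi,\qquad\text{where }\Psi=\sum_{i\in J}c_{i,0}\Phi .
\]

\emph{Step 4: counting leading terms.} Order the subsets $I\subseteq J$ by
$\sum_{i\in I}2^i$. Let $\Phi_I$ consist of the $\phi\in\Phi$ with
$\Delta_{I'}\phi=0$ for all $I'>I$. Put $\alpha_I=\dim\Delta_I\Phi_I$, so that
$\sum_I\alpha_I=\dim\Phi$. Define $\Psi_I$ and $\beta_I$ in the same way from
$\Psi$. For $i\notin I$ we have
\[
\Delta_I(c_{i,0}\phi)=c_{i,0}\Delta_I\phi,\qquad
\Delta_{I\cup\{i\}}(c_{i,0}\phi)
=(c_{i,1}-c_{i,0})\Delta_I\phi+c_{i,1}\Delta_{I\cup\{i\}}\phi .
\]
So if $\phi\in\Phi_I$, then $c_{i,0}\phi\in\Psi_{I\cup\{i\}}$, and the last term
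vanishes. Since $c_{i,1}-c_{i,0}$ is monic, $\beta_{I\cup\{i\}}\ge\alpha_I$.

Let $d$ be the largest size of a set $I$ with $\alpha_I\ne0$. Summing over the
pairs $(I,i)$ with $|I|\le d$ and $i\notin I$ gives
\[
(|J|-d)\dim\Phi\le(d+1)\dim\Psi\le(d+1)(C+1)\dim\Phi .
\]
Hence $d+1\ge|J|/(C+2)$. Lemma \ref{lem:diff} with $L=2$ gives $2^d$ independent
nonzero subobjects of $W$, which proves \eqref{eq:many}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
Put $N_j=2^jN_0$, $\kappa_0=\min(\delta(V),\delta(W))$ and
$\kappa_{j+1}=\kappa_j/(9CKN_{j+1})$. Then
$\log(1/\kappa_{j+1})=O((j+1)^2+(j+1)\log N_0)$. So for large $N_0$ we have
$\kappa_{j+1}\ge2^{-\eta\sqrt{N_j}}$ for all $j$.

Start with $G_0=V$, and apply Main Lemma \ref{lem:scales} on alternate sides. We
get tuples $a_j\in G_j^{N_j}$ with distinct entries, and $a_j$-definable
subspaces $G_{j+1}$ with $\kappa_{j+1}/K<\delta(G_{j+1})\le\kappa_{j+1}$.
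Repeated use of Lemma \ref{lem:dim}(i) gives
\[
\delta(T_{j,k})\le C\sum_{i>j}2N_i\kappa_i=\frac2{9K}\sum_{i\ge j}\kappa_i
\le\frac{4\kappa_j}{9K}<\frac{\delta(G_j)}2 .
\]
So the hypothesis of Lemma \ref{lem:code} holds, while its conclusion fails.
\end{proof}

\section{Bilinear maps of finite chain rank}\label{sec:chains}

\subsection{Introduction}

From now on the theory is $\omega$-categorical and $\NTP$, and the bilinear map
is arbitrary again. For definable $X\le V$ and $Y\le W$, the \emph{almost
annihilators}
\[
X^\perp=\{w\in W:Xw\text{ is finite}\},\qquad
Y^\perp=\{c\in V:cY\text{ is finite}\}
\]
are definable subspaces. They depend only on the $\sim$-classes of $X$ and $Y$.

\begin{fact}[{\cite[Section 5]{DW}}]\label{fact:perp}
The following are equivalent: $X\lesssim Y^\perp$; $Y\lesssim X^\perp$; there are
definable subspaces of finite index in $X$ and $Y$ whose products span a finite
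space.
\end{fact}

We write $X\perp Y$ in this case. If $X_0\le X$ and $Y_0\le Y$ satisfy
$X_0\perp Y$ and $X\perp Y_0$, then there is an induced bilinear map on
$X/X_0\times Y/Y_0$ \emph{up to isogeny}. By this we mean that we first replace
the four spaces by subspaces of finite index, and divide $U$ by a finite
subspace.

\begin{thm}\label{thm:bilinear}
If $\rk(W)$ and $\rk(U)$ are finite, then $V\perp W$.
\end{thm}

In this section we use the category $\cA$ of all spaces over $\Fp$, with
arbitrary parameters. The short spaces form a Serre class in it. For closure
under extensions, note that a step of infinite index in a chain remains one
either in a given subspace or in the quotient.

\subsection{What we get from $\NTP$}

\begin{fact}[{\cite[Corollary 2.3]{CKS}}]\label{fact:CKS}
For a definable family of subgroups of a definable abelian group there is $s$
such that any finite intersection of members has finite index in the intersection
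of at most $s$ of them.
\end{fact}

We fix such an $s$ for the annihilators of elements, on both sides.

\begin{lem}\label{lem:split}
If $X\not\perp Y$, then there are definable $X'\le X$ and $Y'\le Y$ with
$X'\perp Y'$, $X'\not\perp Y$ and $X\not\perp Y'$.
\end{lem}
\begin{proof}
Up to isogeny, pass to the infinite spaces $X/(X\cap Y^\perp)$ and
$Y/(Y\cap X^\perp)$, and call them $V$ and $W$. It is enough to find infinite
definable $X'\perp Y'$ in these. Suppose there are none.

Let $F\le V$ be finite with $\ann(F)$ infinite. Then $\ann(F)^\perp$ is finite
and contains $F$. By Fact \ref{fact:CKS} it belongs to a fixed definable family,
so $|F|$ is bounded. Take $F$ maximal. Similarly, take a maximal finite
$F'\le\ann(F)$ with $\ann(F')$ infinite. The induced map on
$\ann(F')/F\times\ann(F)/F'$ has finite annihilators, contradicting Proposition
\ref{prop:finite}.
\end{proof}

\begin{lem}\label{lem:long}
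Suppose that $X\not\perp Y$.
\begin{enumerate}
\item[(i)] The definable subspace $\{c\in X:cY\text{ is short}\}$ has infinite
index in $X$, and $Y/(Y\cap X^\perp)$ is long.
\item[(ii)] There are $c_1,c_2,\ldots\in X$ such that each $c_iK_{i-1}$ is long,
where $K_i=Y\cap\ann(c_1,\dots,c_i)$.
\end{enumerate}
The same holds with the sides exchanged.
\end{lem}
\begin{proof}
Applying Lemma \ref{lem:split} to $(X,Y_{i-1})$ repeatedly, we get
$Y=Y_0\ge Y_1\ge\cdots$ and $X_i\le X$ with $X_i\perp Y_i$ and
$X_i\not\perp Y_{i-1}$. Choose $c_i\in(X_i\cap Y_i^\perp)\setminus Y_{i-1}^\perp$.
Then $Y_{i-1}\lesssim K_{i-1}$, so $K_i$ has infinite index in $K_{i-1}$.

Each $K_i$ is commensurable with $Y\cap\ann(b)$ for some $b\in X^s$. There are
finitely many types of such $b$. So for one of them, $Y/(Y\cap\ann(b))$ has
arbitrarily long chains from a fixed definable family, and is long by
compactness. It embeds in $\prod_jb_jY$. We have shown that whenever
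$X\not\perp Y$, some $c\in X$ has $cY$ long.

Hence the subspace in (i) is perpendicular to $Y$, and so has infinite index in
$X$. In particular $cY$ is long for some $c\in X\cap X^{\perp\perp}$. As
$c(Y\cap X^\perp)$ is then finite, $Y/(Y\cap X^\perp)$ is long. For (ii), use (i)
to choose $c_i\in X_i\cap Y_i^\perp$ with $c_iY_{i-1}$ long.
\end{proof}

\subsection{What we get from finite chain rank}

Chain rank does not increase on sections. For spaces, it is unchanged by passing
to a subspace of finite index or dividing by a finite subspace.

\begin{lem}\label{lem:rank}
\begin{enumerate}
\item[(i)] Modulo a Serre class containing the short spaces, a space $P$ has at
most $\rk(P)$ independent nonzero subobjects.
\item[(ii)] For definable groups $N\trianglelefteq H$ we have
$\rk(H)\le\rk(N)+\rk(H/N)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) If $X_1,\dots,X_n$ are independent and nonzero with sum $X$, then $X$ maps
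onto $\prod_i(X/\sum_{j\ne i}X_j)$, and these factors are long.

(ii) Let $P=\bigoplus_{i<n}P_i$ be a section of $H$ with all $P_i$ long. It has a
subspace $P'$ which is a section of $N$, with $P/P'$ a section of $H/N$. Take $I$
maximal such that $P'\cap\sum_{i\in I}P_i$ is short, and work modulo the short
spaces. The $P_i$, $i\in I$, are independent and nonzero in $P/P'$. The
$P'\cap\sum_{i\in I\cup\{j\}}P_i$, $j\notin I$, are independent and nonzero in
$P'$. Now apply (i).
\end{proof}

\begin{lem}\label{lem:operators}
Let $\cS$ be a Serre class in $\cA$ which contains the short spaces and is
invariant over a finite set. Let $f_i:Y\to P$, $i<\omega$, be uniformly definable
linear maps, with $\rk(P)$ finite. If $\ker(f_i-f_j)\in\cS$ for all $i\ne j$,
then $Y\in\cS$.
\end{lem}
\begin{proof}
Work modulo $\cS$, and suppose $Y\ne0$. Since $Y$ embeds in $P$, Lemma
\ref{lem:rank}(i) gives a nonzero $Z\le Y$ in which any two nonzero subobjects
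meet. Let $E$ be a finite set over which $Y,Z,P$ are definable and $\cS$ is
invariant. The hypothesis on pairs of maps is $E$-definable. So we may replace
the $f_i$ by an $E$-indiscernible sequence indexed by $\mathbb Q$.

We are in the setting of Subsection \ref{sub:germs}, with one row and
$\cS_B=\cS\cap\cA_{EB}$. The germ of $f_1-f_0$ on $Z$ is nonzero. By Lemma
\ref{lem:diff}, $P$ has arbitrarily many independent nonzero subobjects,
contradicting Lemma \ref{lem:rank}(i).
\end{proof}

\subsection{Proof of Theorem \ref{thm:bilinear}}

Take a counterexample with $\rk(W)$ least. Replacing $V$ by its finite index
subspace $V^{\perp\perp}$, we may assume that $cV^\perp$ is finite for all
$c\in V$. Thus $V\not\perp Y$ whenever some $cY$ is infinite. We begin with three
observations about definable $X\le V$ and $Y\le W$.
\begin{enumerate}
\item[(A)] \emph{If $X\not\perp Y$, then $X^\perp/(X^\perp\cap Y)$ is short.}
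Indeed, $Y/(X^\perp\cap Y)$ has chain rank $\rk(W)$, by minimality. Its product
with $X^\perp/(X^\perp\cap Y)$ is a section of $W$.
\item[(B)] \emph{Any two spaces of the form $X^\perp$ are comparable under
$\lesssim$.} If $X_1^\perp\not\lesssim X^\perp$, then
$X^\perp/(X^\perp\cap X_1^\perp)$ is short by (A). So $X_1\perp X^\perp$ by Lemma
\ref{lem:long}(i).
\item[(C)] \emph{If $cX^\perp$ is long, then $\ann(c)\lesssim X^\perp$.} This is
(A) for $Y=\ann(c)$.
\end{enumerate}

\begin{claim}\label{cl:inside}
If $cY$ is long, then there is $X$ such that $X\not\perp Y$ and $cX^\perp$ is
long.
\end{claim}
\begin{proof}
Suppose not. Consider the spaces $H_b=c(\ann(b)^\perp)$, for those $b\in Y^s$
with $\ann(b)\not\perp Y$. They form a definable family of short spaces, which is
nonempty since $b=0$ qualifies. By (B) they are comparable under $\lesssim$. As
they are short and $b$ has finitely many possible types, their strict chains have
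bounded length. So there is a $\lesssim$-greatest member $H$. Choose $e$ with
$[H_b:H_b\cap H]<p^e$ for all such $b$.

Let $w\in Y^e$ be such that $cw_1,\dots,cw_e$ are linearly independent modulo
$H$. We have $\ann(w)\sim\ann(b)$ for some $b\in Y^s$, and all the $w_i$ lie in
$\ann(b)^\perp$. By the choice of $e$, this forces $\ann(w)\lesssim Y^\perp$.

Since $cY$ is long, it is infinite modulo $H$. So in any subspace of finite index
in $Y$ there are infinitely many $e$-tuples whose pairwise differences are as
above. Up to isogeny, they give maps $V/Y^\perp\to U^e$ whose differences have
finite kernel. By Lemmas \ref{lem:rank}(ii) and \ref{lem:operators}, $V/Y^\perp$
is short. As $V\not\perp Y$, this contradicts Lemma \ref{lem:long}(i).
\end{proof}

Let $\gen P$ be the Serre class generated by a space $P$ and the short spaces.
Its members are the spaces with a finite definable filtration whose factors are
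short or definably isomorphic to sections of $P$.

\begin{claim}\label{cl:generate}
If $cY$ is long, then $\gen{cY}=\gen{cW}$.
\end{claim}
\begin{proof}
Apply Claim \ref{cl:inside} twice, to get $Y_1=X_1^\perp$ and $Y_2=X_2^\perp$
with $X_1\not\perp Y$, $X_2\not\perp Y_1$, and $cY_1$, $cY_2$ long. By (A), both
$cY_1$ and $cY_2$ lie in $\gen{cY}$. By (C), $\ann(c)\lesssim Y_2$. So
$(Y_1+Y_2)/Y_2$ lies in $\gen{cY_1}\subseteq\gen{cY}$.

By Lemma \ref{lem:long}(i), any subspace of finite index in $X_2$ contains
elements $f_i$, $i<\omega$, with $(f_i-f_j)Y_1$ long for $i\ne j$. By (C),
$\ann(f_i-f_j)\lesssim Y_1$. Up to isogeny, the $f_i$ therefore give maps
$W/Y_2\to U$ whose differences have their kernels in $\gen{cY}$. By Lemma
\ref{lem:operators}, $W/Y_2\in\gen{cY}$. Hence $cW/cY_2\in\gen{cY}$, and so
$cW\in\gen{cY}$.
\end{proof}

Now take $c_i$ and $K_i$ from Lemma \ref{lem:long}(ii), applied to $V$ and $W$.
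Modulo the short spaces, any $\rk(U)+1$ of the $c_iW$ are dependent. For a
minimal dependent subfamily, the kernel of the sum map is nonzero and embeds in
every member. By Claim \ref{cl:generate}, these members generate the same Serre
class. So there are only finitely many classes $\gen{c_iW}$. Passing to a
subsequence, which keeps the $c_iK_{i-1}$ long, we may assume they are all equal.
By Claim \ref{cl:generate} again,
\[
c_jW\in\gen{c_iK_{i-1}}\quad\text{for all }i,j .
\]
We have $K_{i-1}\sim\ann(b)$ for some $b\in V^s$, and there are finitely many
types of triples $(c_i,c_j,b)$. So these memberships are all witnessed by
filtrations of length at most some fixed $m$.

Fix $n$. Let $A$ be a finite set containing $c_1,\dots,c_n$ and the parameters of
the witnesses for $i,j\le n$. Let $\ell$ denote length in $\cA_A$ modulo the
short spaces, and put $M=\max_{j\le n}\ell(c_jW)>0$. Then
$\ell(K_{i-1}/K_i)=\ell(c_iK_{i-1})\ge M/m$ for each $i\le n$. On the other hand,
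by Fact \ref{fact:CKS}, $W/K_n$ maps with finite kernel to a product of at most
$s$ of the $c_jW$, $j\le n$. Thus
\[
nM/m\le\ell(W/K_n)\le sM .
\]
This fails for $n>ms$, and the theorem is proved.\qed

\section{$\omega$-categorical groups of finite chain rank}\label{sec:groups}

\subsection{Solvable groups}

\begin{fact}[{\cite[Theorem 1.2]{AM}}]\label{fact:AM}
A countable solvable $\omega$-categorical group is nilpotent-by-finite or
interprets the infinite atomless Boolean algebra.
\end{fact}

\begin{lem}\label{lem:solvable}
A definable solvable group $G$ of finite chain rank is
finite-by-abelian-by-finite.
\end{lem}
\begin{proof}
Infinite Boolean algebras have $\TP$. So by Fact \ref{fact:AM} the Fitting
subgroup, which is definable, is nilpotent of finite index. We may thus assume
that $G$ is nilpotent. It has a definable central series with factors of prime
exponent. By induction on the length of this series, we find a definable
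finite-by-abelian subgroup of finite index.

Let $Z$ be the bottom term, of exponent $p$. By induction, after passing to
finite index, $G'Z/Z$ is finite. For $x,y\in G$, the elements centralizing $x$
and $y$ modulo $Z$ form a subgroup of finite index, and they centralize $[x,y]$.
Hence $H=C_G(G')$ has finite index. It has class at most $2$, and $H'\cap Z$ has
finite index in $H'$, so $(H')^p$ is finite. The commutator induces a bilinear
map of spaces
\[
H/H'H^p\times H/H'H^p\to H'/(H')^p .
\]
By Theorem \ref{thm:bilinear} and Fact \ref{fact:perp}, a definable subgroup of
finite index in $H$ has finite derived subgroup.
\end{proof}

\subsection{$p$-groups}

Definable $p$-groups are locally finite, hence locally nilpotent. We need four
facts about abstract groups.

\begin{fact}\label{fact:groups}
\begin{enumerate}
\item[(i)] Maximal subgroups of locally nilpotent groups are normal
\cite[12.1.5]{Rob}.
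\item[(ii)] Infinite locally finite groups have infinite abelian subgroups
\cite[14.3.7]{Rob}.
\item[(iii)] A group whose conjugacy classes are boundedly finite has finite
derived subgroup \cite[14.5.11]{Rob}.
\item[(iv)] If the indices $[H:H\cap K]$ are bounded on a nonempty family of
subgroups, then some subgroup commensurable with its members is invariant under
all automorphisms that preserve the family \cite{Sch}.
\end{enumerate}
\end{fact}

By (iii), the \emph{FC-centre} of a definable group, consisting of the elements
with finitely many conjugates, is finite-by-abelian. It is definable, being
invariant. For the same reason, (iv) yields a definable subgroup when applied to
a definable family.

\begin{lem}\label{lem:chain}
Fact \ref{fact:CKS} also holds for definable families of subgroups of a definable
$p$-group.
\end{lem}
\begin{proof}
We first check that if a subgroup $K$ meets only finitely many double cosets of a
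subgroup $H$, then $K\lesssim H$. There are finitely many groups $\gen{H,S}$ with
$S\subseteq K$. Let $L<L'$ be consecutive in a maximal chain of them, and let
$k\in(K\cap L')\setminus L$. Take $D$ maximal subject to $L\le D<L'$ and
$k\notin D$. Since $\gen{L,k}=L'$, the group $D$ is maximal in $L'$, so it has
index $p$ by Fact \ref{fact:groups}(i). Also $K\cap D=K\cap L$, as $L$ and $L'$
are consecutive. Hence $[K\cap L':K\cap L]\le p$, and $K\lesssim H$ follows.

Now we argue as in \cite{CKS}. Let $H_1,\dots,H_n$ be members of the family with
$\bigcap_{j\ne i}H_j\not\lesssim H_i$ for all $i$. Choose
$b_{i,t}\in\bigcap_{j\ne i}H_j$, $t<\omega$, in distinct double cosets of $H_i$.
A product $b_{1,t_1}\cdots b_{n,t_n}$ lies in $H_ib_{i,t_i}H_i$ for each $i$. So
$n$ is bounded, by $\NTP$ and compactness.
\end{proof}

The next lemma is a version of the usual construction of definable envelopes.

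\begin{lem}\label{lem:envelope}
A definable $p$-group has a definable family of finite-by-abelian subgroups with
the following property. Each finite abelian subgroup $Q$ lies in a member $A$
such that $A^g\sim A$ for all $g$ normalizing $Q$. In particular, if the group is
infinite then so is some member.
\end{lem}
\begin{proof}
By Lemma \ref{lem:chain}, $C(Q)$ has finite index in $C(b)$ for a tuple $b$ from
$Q$ of bounded length. Let $A$ be the FC-centre of $C(b)$. It contains $Q$, and
it is commensurable with the FC-centre of $C(Q)$. The last statement follows from
Fact \ref{fact:groups}(ii), since the finite members have bounded size.
\end{proof}

\begin{lem}\label{lem:action}
Let $G$ be a definable $p$-group of finite chain rank, let $A\le G$ be definable
and finite-by-abelian, and let $N=\{g\in G:A^g\sim A\}$. Then $N$ has normal
subgroups $F\le A_1$ and $D$ such that $F$ is finite, $A_1\sim A$, $D$ has finite
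index in $N$, and $[A_1,D]\le F$.
\end{lem}
\begin{proof}
The group $N$ is definable. Apply Fact \ref{fact:groups}(iv) to the
$N$-conjugates of $A$, and take the FC-centre of the resulting group. This lets
us assume that $A$ is normal in $N$. Dividing by $A'$, we may assume that $A$ is
abelian.

Let $D$ be the definable normal subgroup of those $g\in N$ with $[A,g]$ finite.
The groups $\{(a^g,a):a\in A\}$, $g\in D$, are uniformly commensurable. Fact
\ref{fact:groups}(iv) gives a definable $\Gamma\le A\times A$ commensurable with
the diagonal. It is invariant under $D$ acting on the first coordinate, and under
$N$ acting on both. Let $A_1$ be its first projection, and let
$F=\{a:(a,1)\in\Gamma\}$. These are normal in $N$, with $A_1\sim A$, $F$ finite
and $[A_1,D]\le F$.

Suppose that $N/D$ is infinite. By Lemma \ref{lem:envelope} it has an infinite
definable finite-by-abelian subgroup $B$. The group $(A_1/F)\rtimes B$ is
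solvable, and has finite chain rank by Lemma \ref{lem:rank}(ii). By Lemma
\ref{lem:solvable}, $[A_1/F,g]$ is finite for some $g\ne1$ in $B$. This
contradicts the definition of $D$.
\end{proof}

\begin{prop}\label{prop:p}
A definable $p$-group $G$ of finite chain rank is solvable.
\end{prop}
\begin{proof}
It is enough to bound the derived length of a finite $P\le G$. Let $Q$ be a
maximal abelian normal subgroup of $P$, so that $C_P(Q)=Q$. Take $A\ge Q$ from
Lemma \ref{lem:envelope}, and $N,F,A_1,D$ from Lemma \ref{lem:action}. Then
$P\le N$. As $A$ comes from a fixed definable family, we may assume that $|F|$,
$[A:A\cap A_1]$ and $[N:D]$ are at most $p^e$, with $e$ independent of $P$.

The group $P\cap D$ acts trivially on $(Q\cap A_1)/(Q\cap F)$. So it acts
trivially on the factors of a series of length at most $2e+1$ in $Q$. Hence
$(P\cap D)/(Q\cap D)$ is nilpotent of class at most $2e$, and $P$ has derived
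length at most $3e+1$.
\end{proof}

\subsection{Proof of the main results}

For a finite nonabelian simple group $F$, let $B(F)$ be the group of locally
constant functions from the Cantor space to $F$. Let $B^-(F)$ be the subgroup of
those functions which are trivial at a given point.

\begin{fact}\label{fact:Wilson}
A countably infinite $\omega$-categorical characteristically simple group is
elementary abelian, a perfect $p$-group, or isomorphic to some $B(F)$ or $B^-(F)$
\cite{Wil,Apps}. The groups $B(F)$ and $B^-(F)$ have $\TP$
\cite[Section 2]{KLS}.
\end{fact}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Work in the countable model. The characteristic subgroups of $G$ are definable
and finite in number. The factors of a maximal chain of them are
characteristically simple. By Fact \ref{fact:Wilson} and Proposition
\ref{prop:p}, each factor is finite or abelian. The intersection of the
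centralizers of the finite factors is therefore a definable solvable subgroup of
finite index. Apply Lemma \ref{lem:solvable} to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:op}]
The theory is NIP, hence $\NTP$. For a definable group $H$, the component
$H^{00}$ exists \cite{She} and is invariant over the parameters of $H$. By
$\omega$-categoricity it is definable of finite index, uniformly in families.
Also $H\lesssim K$ implies $H^{00}\le K^{00}$.

Suppose that $\bigoplus_{i<n}P_i$ is a section of $G$ with all $P_i$ long. Taking
components, we get uniformly definable chains
$P_i\ge H_{i,0}>H_{i,1}>\cdots$. Let $\varphi_i(x,a_{i,j})$ say that $x$
represents an element of the section whose $i$-th coordinate is in $H_{i,j+1}$.
Given $\eta$, choose the $i$-th coordinate in
$H_{i,\eta(i)}\setminus H_{i,\eta(i)+1}$ for each $i$. This shows that the
op-dimension is at least $n$.

So $\rk(G)$ is finite, and Theorem \ref{thm:main} applies. The FC-centre of $G$
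then has finite index, so it contains $G^{00}$. Each of its elements is
centralized by $G^{00}$. Hence $G^{00}$ is abelian.
\end{proof}

\subsection{Concluding remarks}

It is observed in \cite[Section 2]{KLS} that pure abelian-by-finite groups are
stable, and it is asked there whether a pure $\omega$-categorical NIP group can
be unstable. Theorem \ref{thm:op} gives a partial answer.

\begin{cor}
The op-dimension of a pure $\omega$-categorical group is either zero or infinite.
\end{cor}

\begin{rem}
The finite normal subgroup in Theorem \ref{thm:main} is needed even in chain rank
zero. For odd $p$, the infinite extraspecial group of exponent $p$ is
$\omega$-categorical and supersimple, and it is not abelian-by-finite (see
\cite{DW}).
\end{rem}

\begin{problem}\label{prob}
Does Theorem \ref{thm:main} hold without the assumption on the chain rank, at
least for NIP theories?
\end{problem}

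By the arguments of this section, it would suffice to remove that assumption from
Theorem \ref{thm:bilinear}. Lemmas \ref{lem:split} and \ref{lem:long} do not use
it, but the rest of our proof of that theorem does.

\end{document}
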